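# The second term in Dyson's formula for the two-component charged Bose gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the ground state energy of $N$ bosons with charges $\pm1$ is $-AN^{7/5}+BN+o(N)$, where $A$ is Dyson's constant and $B>0$ is explicit.

## 1. The result

Let $E(N)$ be the ground state energy of
$$\sum_{i=1}^N-\tfrac12\Delta_i+\sum_{i<j}\frac{e_ie_j}{|x_i-x_j|},$$
minimized over $e_i=\pm1$. Put
$$I_0=\frac{2^{3/2}\Gamma(3/4)}{5\pi^{1/4}\Gamma(5/4)},\qquad -A=\min_{\|\Phi\|_2=1}\int_{\mathbb R^3}\left(\tfrac12|\nabla\Phi|^2-I_0|\Phi|^{5/2}\right),$$
and let $\Phi$ be the positive radial minimizer.

**Previous results.** Dyson [D] proved $E(N)\le-cN^{7/5}$, and Conlon, Lieb and Yau [CLY] proved $E(N)\ge-CN^{7/5}$. The best result known to me is Dyson's formula $E(N)=-AN^{7/5}+o(N^{7/5})$. The lower bound is due to Lieb and Solovej [LS], who note that their proof saves an unspecified power of $N$. The upper bound is due to Solovej [S], whose proof gives an error $O(N^{7/5-1/35})$.

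We determine the true order of the remainder and its coefficient. Define
$$\nu=\frac{\sqrt2\,\Gamma(5/4)}{3\pi^{3/4}\Gamma(3/4)},\qquad I_1=\frac1{2\pi^2}\int_0^1\!\!\int_0^1\frac{(x+y)\sqrt{xy}}{\sqrt{(1-x^2)(1-y^2)}}\,\frac{\operatorname{artanh}t}{t}\,dx\,dy,$$
where $t=\sqrt{xy(1-x^2)(1-y^2)}/(x+y)$.

**Theorem.** *As $N\to\infty$,*
$$\boxed{E(N)=-AN^{7/5}+BN+o(N),\qquad B=\frac1{3\pi}-I_1+\frac{5\nu}{48}\int\frac{|\nabla\Phi|^2}{\Phi^{1/2}}.}$$
*Moreover $B\ge19/(3780\pi)>0$.*

Three effects contribute to $B$: a gradient correction to the Bogoliubov energy, the depletion of the condensate, and three-particle correlations beyond Bogoliubov theory. Sections 3–4 study the Bogoliubov energy. Sections 5–8 prove the lower bound, and Section 9 proves the upper bound.

The proof adapts several known ideas:

- Section 3 uses the uncertainty principle in the spirit of Pitaevskii and Stringari, and completes squares as in work of Brietzke, Fournais and Solovej.
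- Section 6 combines the approximating Hamiltonian method of Bogoliubov Jr. with Gaussian domination as used by Dyson, Lieb and Simon.
- Lemma 7 is modelled on the electrostatic estimates of Onsager and of Fefferman and de la Llave.
- Cubic correlations in trial states go back to Yau and Yin.

## 2. Preliminaries

We write $\bar dp=dp/(2\pi)^3$ and $\langle x\rangle=(1+x^2)^{1/2}$. For operators, $\|\cdot\|_r$ is the Schatten norm and $\langle\cdot\rangle$ is an expectation.

### Scaling and fields

Put $\varepsilon=N^{-1/5}$ and $\alpha=1/100$. Measure lengths in units of $\varepsilon^2$ and energies in units of $\varepsilon^{-4}$. As in [LS], treat the charges as variables, and work on the bosonic Fock space over $L^2(\mathbb R^3;\mathbb C^2)$. The Hamiltonian is $\mathcal T+\mathcal W_0$, where
$$\mathcal T=d\Gamma(p^2/2),\qquad \mathcal W_m=\varepsilon^2\sum_{i<j}e_ie_jv_m(x_i-x_j),\qquad v_m(x)=e^{-m|x|}/|x|.$$
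The claim becomes $\varepsilon^4E(N)=-A\varepsilon^{-3}+B\varepsilon^{-1}+o(\varepsilon^{-1})$. For $m>0$ let $h=(p^2+m^2)/2$, so that convolution with $v=v_m$ is $2\pi h^{-1}$.

Let $a=2^{-1/2}(a_++a_-,\,a_+-a_-)$, where $a_\pm$ annihilate the two species. The charge density is $Q=a^*\sigma a$, where $\sigma$ exchanges the two components. Given a state $\Psi$, put
$$\phi=\langle a\rangle=\varepsilon^{-1}u(\varepsilon\,\cdot),\qquad b=(c,d)=a-\phi,\qquad n_+=\int\|b_x\Psi\|^2dx,$$
$$q=b^*\sigma b-\langle b^*\sigma b\rangle,\qquad \xi=\big(c+c^*,\,-i(c-c^*),\,d+d^*,\,-i(d-d^*)\big).$$
We identify $\mathbb C^2$ with $\mathbb R^4$. Smeared fields such as $\xi(f)$ and $q(f)$ are extended complex linearly in $f$.

### The Dyson functional

With $\mu=7A/5$, we have $-\frac12\Delta\Phi-\frac54I_0\Phi^{3/2}+\mu\Phi=0$. The function $\Phi$ decays exponentially. Harnack's inequality and elliptic estimates give $|\partial^\beta\Phi|\le C_\beta\Phi$.

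We use three known facts. The minimizer is unique up to symmetries [K]. Minimizing sequences are precompact in $H^1$ up to translations [CL]. The linearized operators $L_+$ and $L_-$ have kernels spanned by the $\partial_j\Phi$ and by $\Phi$, respectively [CGNT, §2.1].

For $u\in H^1(\mathbb R^3;\mathbb C^2)$, let $\mathsf d$ be the $H^1$ distance from $u$ to $\{z\Phi(\cdot-y):|z|=1\}$. On bounded subsets of $H^1$, with $s=\|u\|_2^2$,
$$\tfrac12\|\nabla u\|_2^2-I_0\int|u|^{5/2}+A+\mu(s-1)+A(s-1)^2\ge c\,\mathsf d^2.\tag{2.1}$$
Indeed, the first two terms are at least $-As^{7/5}$, and $s^{7/5}\le\frac35s+\frac25s^2$. So the left side stays nonnegative when its last coefficient is reduced to $2A/5$. By nondegeneracy, its Hessian therefore vanishes only in directions tangent to the set of minimizers. This proves (2.1) near that set, and compactness proves it elsewhere.

### The constants

Let $W=\sqrt{4\pi}\,\Phi$. At a macroscopic point $X=\varepsilon x$, define the symbols $h_p=p^2/2$ and
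$$\Omega_p=\sqrt{h_p^2+W^2},\quad s_p=\frac{\Omega_p-h_p}{2\sqrt{h_p\Omega_p}},\quad g_p=\frac{\sqrt\pi\,W}{\sqrt{h_p\Omega_p}},\quad \zeta(k,p)=\frac{g_ks_p+g_ps_k}{\Omega_k+\Omega_p+h_{k+p}}.$$
The substitution $x=(\Omega-h)/W$ and an angular integration give
$$\int s_p^2\,\bar dp=\nu\Phi^{3/2},\qquad \iint g_ks_p\zeta\,\bar dk\,\bar dp=I_1\Phi^2.\tag{2.2}$$
Set $P=\int\Phi^{-1/2}|\nabla\Phi|^2$, $\mathcal G=\frac{17}{48}\nu P$ and $n_*=\nu\int\Phi^{3/2}$. Testing the equation for $\Phi$ against $\Phi^{1/2}$ gives $P/4+\mu\int\Phi^{3/2}=\frac54I_0$. Since $\frac54I_0\nu=1/(3\pi)$,
$$B=\mathcal G+\mu n_*-I_1.\tag{2.3}$$

To see that $B>0$, note that the radial function $\frac14\Phi'^2-\frac\mu2\Phi^2+\frac12I_0\Phi^{5/2}$ decreases to zero. Integrating it against $\Phi^{-1/2}$ gives $P\ge I_0/3$.

In the definition of $I_1$ we have $t^2\le\frac14(1-x^2)(1-y^2)$. Hence $t^{-1}\operatorname{artanh}t\le1+\frac19(1-x^2)(1-y^2)$, and beta integrals give $I_1\le\frac1{3\pi}(1+\frac4{315})$. Thus $B\ge\frac1{108\pi}-\frac4{945\pi}=\frac{19}{3780\pi}$.

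### A crude bound

**Lemma 1.** *For fixed $\delta>0$ and $0\le m\le C\varepsilon^{1+\alpha/2}$,*
$$\delta\mathcal T+\mathcal W_m\ge-C_\delta\,\varepsilon^2\mathcal N\big((\mathcal N/N)^{2/5}+\varepsilon^{\alpha/2}\big).$$

*Proof.* Work in the original units with $n$ particles. By [CLY] and scaling, $t\mathcal T+\mathcal W_0\ge-Ct^{-1}n^{7/5}$. This also holds if the particles carry an extra label. Apply it after the one-particle isometry
$$\psi(x,e)\mapsto\left(\cos\tfrac{k\cdot x+\varphi}2\,\psi(x,e),\ \sin\tfrac{k\cdot x+\varphi}2\,\psi(x,-e)\right),$$
and average over $\varphi$. This gives
$$t\mathcal T+\sum_{i<j}e_ie_j\frac{\cos k\cdot(x_i-x_j)}{|x_i-x_j|}\ge-Ct^{-1}n^{7/5}-tk^2n.$$

Take $t=\frac\delta2\min(1,n^{1/5}/|k|)$. Integrate over $|k|\le mn$ against the probability density $m\pi^{-2}(k^2+m^2)^{-2}$, whose Fourier transform is $e^{-m|x|}$. The omitted pair potential is at most $C/(n|x|)$, which costs $\frac\delta2\mathcal T+C_\delta n$. We obtain the lower bound $-C_\delta(n^{7/5}+n^{6/5}m\log(n+1))$. Rescaling and Young's inequality finish the proof. ∎

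## 3. Two inequalities for the Bogoliubov energy

Let $m>0$ and $V\in H^1(\mathbb R^3;\mathbb R^4)$. Put
$$K=Vh^{-1}V^T,\quad T=h^{-1/2}Vh^{-1/2},\quad G_\omega=\frac h{h^2+\omega^2},\quad Y_\omega=G_\omega^{1/2}Vh^{-1/2}.$$
Split $h^{-1/2}$ at $p^2=\omega$ and use the Kato–Seiler–Simon inequality, writing $|V|=|V|^{1/2}|V|^{1/2}$ in the high part. This gives, uniformly in $m$,
$$\|Y_\omega\|_r^r\le C_r\,\omega^{3/2-r}\|V\|_r^r\qquad(2\le r<3).\tag{3.1}$$
In $\omega$-integrals we use $r=9/4$ for $\omega<1$ and $r=11/4$ for $\omega>1$.

With $\ell(t)=\log(1+t)-t$, define
$$\mathcal B(V)=\frac1{2\pi}\int_0^\infty\operatorname{Tr}\ell(Y_\omega^*Y_\omega)\,d\omega,$$
$$\mathcal B^{\rm cl}(V)=\frac1{2\pi}\int_0^\infty\!\!\iint\ell\Big(\frac{|V|^2}{h^2+\omega^2}\Big)dx\,\bar dp\,d\omega=\frac12\iint\Big(\sqrt{h^2+|V|^2}-h-\frac{|V|^2}{2h}\Big)dx\,\bar dp.$$
If $|V|=\sqrt{4\pi}\,|u(\varepsilon\cdot)|$, direct integration gives
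$$\mathcal B^{\rm cl}(V)=\varepsilon^{-3}\Big(-I_0\int|u|^{5/2}+\frac m2\|u\|_2^2\Big)+O\Big(m^2\int|V|^{3/2}\Big).\tag{3.2}$$

**Finite-dimensional approximation.** Let $\Pi_n\to1$ be real finite-rank projections that average over small cubes in a large box of momentum space. Let $h_n\le h$ be $\Pi_n$ times the corresponding step minorant of $h$. Choose the mesh so that $\Pi_nh\Pi_n\le(1+o(1))h_n$. Put $T_n=\Pi_nT\Pi_n$, and define $V_n,K_n,\mathcal B_n$ from $h_n,T_n$. Then $h_n^{1/2}T_n\to h^{1/2}T$ in $\|\cdot\|_4$. Hence $K_n\to K$ in $\|\cdot\|_2$ and $\mathcal B_n\to\mathcal B$.

**Proposition 2.** $D(V):=\mathcal B(V)-\mathcal B^{\rm cl}(V)\ge0$.

*Proof.* Let $\Gamma_1,\dots,\Gamma_4$ be anticommuting Hermitian $4\times4$ matrices with square one, and put $\tilde V=\sum V_j\Gamma_j$. The normalized partial trace of $\tilde Y^*\tilde Y$ is $Y^*Y$. Concavity of $\operatorname{Tr}\ell$ gives $\mathcal B(V)\ge\frac14\mathcal B(\tilde V)$.

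For Hermitian matrices $h>0$ and $\tilde V$, put $Z=(1+\tilde T^2)^{1/2}$. Then
$$2\mathcal B(\tilde V)=\|Zh\|_1-\operatorname{Tr}\big(h+\tfrac12\tilde Vh^{-1}\tilde V\big).$$
In the factorization
$$\binom h{\tilde V}=\binom{h^{1/2}Z^{-1/2}}{h^{1/2}\tilde TZ^{-1/2}}\,Z^{1/2}h^{1/2},$$
both factors have squared Hilbert–Schmidt norm $\operatorname{Tr}Zh$. Therefore
$$\operatorname{Tr}(h^2+\tilde V^2)^{1/2}\le\operatorname{Tr}Zh\le\|Zh\|_1.$$
Apply this to the approximants and use $\tilde V^2=|V|^2$ in the limit. With $M=h^2+\omega^2$, we get
$$\mathcal B(V)\ge\frac1{2\pi}\int_0^\infty\operatorname{Tr}\ell(|V|M^{-1}|V|)\,d\omega.$$

By continuity in $L^4$, it suffices to bound this trace for $V\in C_c^\infty$. Its linear term equals the classical value. On a large torus, its logarithmic term is $\int_0^\infty\operatorname{Tr}(e^{-tM}-e^{-t(M+|V|^2)})\,dt/t$. The Golden–Thompson inequality bounds this below by the classical value. Now let the torus grow. ∎

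Let $\mathsf J$ be the Hermitian involution of $\mathbb C^4$ whose $+1$ eigenspace is spanned by $(1,i,0,0)$ and $(0,0,1,i)$. Then $[\xi(f),\xi(f)^*]=2\langle f,\mathsf Jf\rangle$. Define
$$\mathcal R=\binom1{T^*},\qquad \mathcal D=\mathcal Rh^{1/2},\qquad L=\mathcal Rh\mathsf J\mathcal R^*=\begin{pmatrix}h\mathsf J&h^{1/2}\mathsf JVh^{-1/2}\\h^{-1/2}V^T\mathsf Jh^{1/2}&0\end{pmatrix}.$$
Since $\mathcal R$ is bounded and bounded below, $L$ is self-adjoint on $\{f\in L^2(\mathbb R^3;\mathbb C^5):\mathcal R^*f\in H^2\}$. We have $\mathcal D^*\mathcal D=h+K$ and $\ker L=\ker\mathcal D^*$. Let $P_+,P_0,P_-$ be the positive, zero and negative spectral projections of $L$. Complex conjugation exchanges $P_+$ and $P_-$.

For a linear family of operators $O(f)$ and an operator $S$, write $\|OS\|_\Psi^2=\sum_j\|O(Se_j)\Psi\|^2$, where $(e_j)$ is an orthonormal basis.

**Proposition 3.** *Let $\langle d\Gamma_b(h)\rangle<\infty$. Let $\Upsilon(f)$, for real $f\in L^2(\mathbb R^3;\mathbb R^5)$, be a linear family of commuting symmetric operators. Assume $\|\Upsilon\|_\Psi<\infty$ and $\langle[\xi(f),\Upsilon(f')]\rangle=0$. Put*
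$$\Xi(f)=\xi(\mathcal D^*f)+\Upsilon(f),\quad \mathcal X_+=\tfrac12\|\Xi P_+\|_\Psi^2,\quad \mathcal X_0=\tfrac14\|\Xi P_0\|_\Psi^2,\quad \mathcal X=\mathcal X_++\mathcal X_0.$$
*Then*
$$\big\langle d\Gamma_b(h)+\tfrac14{:}\xi K\xi{:}+\tfrac12\xi\cdot\mathcal D^*\Upsilon\big\rangle+\tfrac14\|\Upsilon\|_\Psi^2\ge\mathcal B(V)+\mathcal X.\tag{3.3}$$
*The cross term means $\operatorname{Re}\langle h^{1/2}b\Psi,\mathcal R^*\Upsilon\Psi\rangle$.*

*Proof.* The part $\Upsilon P_0$ contributes exactly $\mathcal X_0$, so we may remove it. For the approximants, the left side is $\frac14\|\Xi_n\|_\Psi^2-\frac14\operatorname{Tr}(h_n+K_n)$. The hypotheses give
$$\langle[\Xi(f),\Xi(f)^*]\rangle=2\langle f,Lf\rangle,\tag{3.4}$$
and likewise for $\Xi_n$. Hence $\|\Xi_nP_-^n\|_\Psi^2=\|\Xi_nP_+^n\|_\Psi^2+\operatorname{Tr}|L_n|$. The resulting constant is
$$\tfrac14\operatorname{Tr}|L_n|-\tfrac14\operatorname{Tr}(h_n+K_n)=\frac1{2\pi}\int_0^\infty\log\frac{\det(h_n+K_n+i\omega\mathsf J)}{\det(h_n+i\omega\mathsf J)}\,d\omega-\tfrac14\operatorname{Tr}K_n.$$
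We have $\operatorname{Re}(h+i\omega\mathsf J)^{-1}=G_\omega$, and $|\det(1+M)|\ge\det(1+\operatorname{Re}M)$ when $\operatorname{Re}M\ge0$. So the constant is at least $\mathcal B_n$, with equality if $V$ has a fixed direction in $\mathbb R^4$.

The left side of (3.3) converges as $n\to\infty$. Also $L_n\to L$ in the strong resolvent sense, as one sees by using the vectors $f+((T-T_n)f_5,0)$. For $F\in C_c(0,\infty)$, the vectors $\mathcal D_n^*F(L_n)f$ are bounded and converge weakly. Apply Fatou's lemma, and then let $F\uparrow1_{(0,\infty)}$. ∎

By (3.4), every bounded $S$ with range in the domain of $L$ satisfies
$$\|\Xi S\|_\Psi^2\le C\|S\|^2\mathcal X+C\||L|^{1/2}P_-S\|_2^2.\tag{3.5}$$
We also record two consequences of Sobolev's inequality:
$$\|fh^{-1/2}\|\le C\|f\|_3,\qquad \|h^{1/2}fh^{-1/2}\|\le C(\|f\|_\infty+\|\nabla f\|_3).\tag{3.6}$$

## 4. The gradient correction

**Proposition 4.** *If $\varepsilon^{20}\le m\le\varepsilon$ and $\|V(\cdot/\varepsilon)-We_3\|_{H^1}\le C\varepsilon$, then $\varepsilon D(V)\to\mathcal G$.*

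*Proof.* In Steps 1–3 we take the scalar function $V=V_0:=W(\varepsilon\cdot)$ and write $h=p^2/2+z$.

**Step 1: frequency cutoff.** Let
$$D_\omega(z)=\log\det(1+Y_\omega^*Y_\omega)-\iint\log\Big(1+\frac{V^2}{h^2+\omega^2}\Big),\qquad D_*(z)=\frac1{2\pi}\int_0^{\omega_*}D_\omega(z)\,d\omega,$$
with $\omega_*=\varepsilon^{-12}$. By (3.1), frequencies above $\omega_*$ contribute $O(1)$ to $D(V)$. Below $\omega_*$, the quantum and classical linear terms differ by a multiple of
$$\int|\hat V(k)|^2(F(k)-F(0))\,dk,\qquad F(k)=\int h(p)^{-1}\arctan\frac{\omega_*}{h(p+k)}\,dp.$$
The function $F$ is even and has Hessian $O(\omega_*^{-1/2})$. Thus $D(V)=D_*(m^2/2)+O(1)$.

**Step 2: increasing the mass.** Write
$$\mathbf Y=\begin{pmatrix}0&Y_\omega\\Y_\omega^*&0\end{pmatrix}=e^S\begin{pmatrix}0&V\\V&0\end{pmatrix}e^S,\qquad Z=1-(1+i\mathbf Y)^{-1}.$$
Here $S$ is a diagonal function of $h$, with $|S'|\le C/h$ and $|S''|\le C/h^2$. Using $Z^*Z=\operatorname{Re}Z$, we compute
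$$\partial_z^2\log\det(1+Y_\omega^*Y_\omega)=2\operatorname{Tr}(S''+2S'^2)Z^*Z-4\operatorname{Re}\operatorname{Tr}(S'Z)^2.$$
This is $O(\|Zh^{-1}\|_2^2)$. For $\omega\ge1$, the bound $G_\omega\le h/\omega^2$ gives
$$\|Zh^{-1}\|_2^2\le\|\mathbf Yh^{-1}\|_2^2\le C\omega^{-2}(\varepsilon^{-3}z^{-1/2}+\varepsilon^{-1}z^{-3/2}).$$

For $\omega\le1$, let $\chi$ be the indicator of the ball of radius $\varepsilon^{-1/30}(\varepsilon^{-1}+z^{-1/2})$. The kernel of $e^S$ decays faster than any power on the scale $z^{-1/2}$, and $W$ decays exponentially. So $\|\mathbf Y(1-\chi)\|_2=O(\varepsilon^\infty)$, and $\|Zh^{-1}\|_2\le\|\chi h^{-1}\|_2+O(\varepsilon^\infty)$.

The classical term obeys the same bounds. Hence, for $\varepsilon^{40}/2\le z\le1$,
$$|D_*''(z)|\le C\varepsilon^{-1/10}(\varepsilon^{-3}z^{-1/2}+z^{-2}).$$
With $z_0=\varepsilon^{3/2}$, it follows that $D_*(z)=2D_*(z+z_0)-D_*(z+2z_0)+o(\varepsilon^{-1})$. It therefore suffices to treat $z_0\le z\le3z_0$.

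**Step 3: parametrix.** Put
$$M=\begin{pmatrix}0&\omega&V\\-\omega&0&0\\-V&0&0\end{pmatrix},\qquad R=(h+M)^{-1}.$$
Taking a Schur complement shows that $\partial_z\log\det(1+Y_\omega^*Y_\omega)=\operatorname{Tr}(R-R|_{V=0})$. Following Seeley, define left symbols in $(X,p)$ by $r_{-1}=0$ and
$$r_0=\frac1h\Big(1+\frac{M^2-hM}{h^2+\omega^2+W^2}\Big),\qquad r_j=r_0\big(ip\cdot\nabla_Xr_{j-1}+\tfrac12\Delta_Xr_{j-2}\big).$$
The matrix $hr_0$ is smooth and homogeneous of degree zero in $(h,\omega,W)$, and $|\partial^\beta W|\le CW$. By induction,
$$|\partial_X^\beta r_j|\le C\frac{W}{h+\omega+W}\,h^{-1-j/2}\qquad(j+|\beta|\ge1).$$

Thus $(h+M)\operatorname{Op}(\sum_{j<n}\varepsilon^jr_j)-1$ has symbol $O(\varepsilon^nWh^{-1-n/2})$. Multiply by $R$ and factor out $R\langle\varepsilon x\rangle^{-2}$, leaving two Hilbert–Schmidt factors. The error in $R$ has trace norm at most
$$C(1+\omega_*/z)\,\varepsilon^{-3}z^{-1/2}(\varepsilon/\sqrt z)^n.$$
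For large $n$ this is negligible after integration over $z\ge z_0$ and $\omega\le\omega_*$.

Now integrate $\partial_zD_\omega$ from $z$ to infinity, where $D_\omega$ vanishes. The term $r_0$ cancels the classical term. Odd $j$ contribute zero by parity in $p$. A term with $j\ge4$ contributes $O(\varepsilon^{j-3}z^{(3-j)/2}|\log\varepsilon|)=o(1)$ to $D_*$.

For $j=2$, integration by parts in $X$ and then in $p$ gives
$$\iint\operatorname{tr}r_2=\iint\operatorname{tr}\Big(\frac{p^2}3r_0-\frac12\Big)(\nabla_Xr_0)^2=-\frac14\iint\operatorname{tr}(\nabla_Xr_0)^2.$$
The last integrand is bounded by $C|\nabla W|^2h^{-2}(h^2+\omega^2+W^2)^{-1}$. Dominated convergence yields
$$\varepsilon D_*\to\frac1{8\pi}\int dX\int_0^\infty d\omega\int_0^\infty\frac{(2h)^{3/2}}{6\pi^2}\operatorname{tr}(\nabla_Xr_0)^2\,dh.$$

The eigenvalues of $M$ are $0$ and $\pm i\lambda$, where $\lambda^2=\omega^2+W^2$. In its eigenbasis, $\partial_WM$ has two diagonal entries of squared modulus $W^2/\lambda^2$. It also has four entries of squared modulus $\omega^2/(2\lambda^2)$, linking $0$ with $\pm i\lambda$. Using
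$$\int_0^\infty\frac{h^{3/2}\,dh}{(h+x)^2(h+y)^2}=\frac\pi{2(\sqrt x+\sqrt y)^3},$$
we find that the limit is
$$\frac1{24\pi^2}\int|\nabla W|^2\int_0^\infty\frac{\omega^2+W^2/8}{(\omega^2+W^2)^{7/4}}\,d\omega\,dX=\frac{17\sqrt\pi\,\Gamma(5/4)}{384\pi^2\Gamma(7/4)}\int\frac{|\nabla W|^2}{W^{1/2}}=\mathcal G.$$

**Step 4: stability.** First, $\varepsilon^3D(V)\to0$ uniformly when $V(\cdot/\varepsilon)$ is bounded in $H^1$. By (3.1), it suffices to check this for fixed $\omega$. Replacing $Y$ by $Y'$ changes the trace by at most $C(\|Y\|_2+\|Y'\|_2)\|Y-Y'\|_2$. So we may mollify $V$ on the macroscopic scale and replace both momentum factors by $C_c^\infty$ functions. We may then replace $\ell(t)/t$ by a polynomial. For polynomials the claim follows by commuting factors, since each commutator has Hilbert–Schmidt norm $O(\varepsilon^{-1/2})$.

Now let $V_t=(We_3+tw)(\varepsilon\cdot)$ with $\|w\|_{H^1}=1$, and put $F(t)=\varepsilon^3D(V_t)$. With $R_t=(1+i\mathbf Y_t)^{-1}$,
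$$\partial_t^2\operatorname{Tr}\ell(Y_t^*Y_t)=\operatorname{Re}\operatorname{Tr}(R_t\dot{\mathbf Y})^2-\operatorname{Tr}\dot{\mathbf Y}^2.$$
Since $\|R_t\|\le1$, Hölder's inequality bounds the change of this expression between $t$ and $t'$ by $C|t-t'|^{r-2}\|\dot{\mathbf Y}\|_r^r$. By (3.1), and its classical analogue, $F''$ is uniformly Hölder continuous.

Since $F\to0$ uniformly on $[-1,1]$, also $F''\to0$ uniformly on $[-\frac12,\frac12]$. Moreover $F(0)=O(\varepsilon^2)$, and $F\ge0$ by Proposition 2. Evaluating at $t=\pm\lambda\varepsilon$ gives $|F'(0)|\le\varepsilon(C/\lambda+o(1)\lambda)$ for every fixed $\lambda$. Hence $F'(0)=o(\varepsilon)$, and $F(t)=F(0)+o(\varepsilon^2)$ for $|t|\le C\varepsilon$. ∎

## 5. Spatial localization

Put $H_m=\mathcal T+\mathcal W_m-\frac12\varepsilon^2m\mathcal N$. Sections 6–8 prove the following.

**Proposition 5.** *Let $m$ be comparable to $\varepsilon^{1+\alpha}$. Let $\mathcal O$ be a union of $O(\varepsilon^{-\alpha})$ balls of radius $O(1/m)$. Uniformly over $N$-particle states supported in $\mathcal O$,*
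$$\langle H_m\rangle\ge-A\varepsilon^{-3}+B\varepsilon^{-1}-o(\varepsilon^{-1}).$$

*Proposition 5 implies the lower bound in the Theorem.* Take a symmetric state of energy at most $\varepsilon^4E(N)+1$. By Lemma 1, its kinetic and potential energies are $O(\varepsilon^{-3})$. Condition on the positions and charges of $k=\lceil\varepsilon^{-\alpha}\rceil$ particles, called markers, and discard them. The mean energy changes by $O(k\varepsilon^2)$.

Let $m=\varepsilon^{1+\alpha}$. Mollifying a function of the distance to the markers gives a smooth $0\le\vartheta\le1$ with three properties:

- it vanishes within distance $1/m$ of the markers;
- it equals one outside a set $\mathcal O$ as in Proposition 5;
- $|\nabla^j\vartheta|\le(c_0m)^j$ for $j=1,2$, where $c_0$ is a small constant.

Put $\varphi=\frac\pi2\vartheta^{1000}$ and $f=\sin\varphi$. For $\psi=\psi_1+i\psi_2$, integration by parts gives
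$$\|\nabla(e^{i\varphi}\psi)\|^2+m^2\|\psi\|^2\ge\|\nabla\psi_1\|^2+\int(m^2-4|\nabla\varphi|^2-|\Delta\varphi|)|\psi|^2\ge\|\nabla\psi_1\|^2.$$
By duality, the kernel $v_0(x-y)-\cos(\varphi(x)-\varphi(y))v_m(x-y)$ is positive semidefinite. It is continuous and equals $m$ on the diagonal. Thus
$$\mathcal W_0\ge\varepsilon^2\sum_{i<j}e_ie_j(\cos\varphi_i\cos\varphi_j+f_if_j)\,v_m(x_i-x_j)-\tfrac12\varepsilon^2mN.\tag{5.1}$$

We use Fock space localization [L]. For $0\le g\le1$, there is a state with reduced density matrices $g^{\otimes j}\gamma^{(j)}g^{\otimes j}$. In it, a particle at $x$ is retained with probability $g(x)^2$.

Put $r=\varepsilon^{-1-\alpha/2}$ and $F=f^2+\varepsilon^{10}$, so that $(\vartheta+mr)^{2000}\le CF$. Localization with $g=\sqrt{\cos\varphi}$ produces the cosine interaction in (5.1). It uses the kinetic energy with weight $\cos\varphi$, up to a potential bounded by $Cm^2\vartheta^{1998}\le Cr^{-2}F$. The kinetic energy with weight $1-\cos\varphi\ge f^2/2$ remains available.

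For the terms $f_if_j$ we use the sliding lemma ([CLY, Lemma 2.1]; see [LS, Lemma 4.1]). Fix a radial $\chi\ge0$ with $\sqrt\chi\in C_c^\infty$ and $\int\chi^2=1$, and let $\chi_z=\chi(\cdot/r-z)$. The lemma says that, for large $C$, the kernel
$$v_m(x-y)-v_{m+C/r}(x-y)\int\chi_z(x)\chi_z(y)\,dz$$
is positive semidefinite. Its diagonal value is $C/r$.

Let $f_z$ be the maximum of $f$ on $\operatorname{supp}\chi_z$, and let $n_z$ be the number of particles there. Write $f\chi_z=f_z\|\chi\|_\infty g_z^2$. On this support, $f_z^2\le CF$ and $f_z^2|\nabla g_z|^2\le Cr^{-2}F$. Apply Lemma 1 to the state localized by $g_z$. The terms $f_if_j$ are then bounded below by the expectation of
$$-C\delta\sum_ip_iF_ip_i-o(\varepsilon^2)\sum_iF_i-C_\delta\varepsilon^2\int f_z^2n_z(n_z/N)^{2/5}dz.$$

For small $\delta$, the first term is absorbed by the remaining kinetic energy, up to $o(1)$. Cells with $n_z\le\varepsilon^{\alpha/2}N$ contribute $o(\varepsilon^2)\sum F_i$. Any other cell with $f_z\ne0$ contains no marker. Given the unordered configuration, this has probability at most $\exp(-\varepsilon^{-\alpha/2})$, so such cells are negligible.

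The mean number of particles removed by localization is at least $\frac12\langle\sum f_i^2\rangle$. Hence there exist $n\le N$, a set $\mathcal O$, and an $n$-particle state in $\mathcal O$ with
$$\varepsilon^4E(N)\ge\langle H_m\rangle-o(\varepsilon^2)(N-n)-o(\varepsilon^{-1}).$$
Lemma 1 and Dyson's upper bound force $n\ge cN$. Proposition 5, rescaled to $n$ particles, now gives
$$E(N)\ge-An^{7/5}+Bn-o(N^{2/5})(N-n)-o(N)\ge-AN^{7/5}+BN-o(N).\qquad∎$$

## 6. A state with controlled fluctuations

Let $U(x)=m^2\operatorname{dist}(x,\mathcal O)^2$. Then $\int(1+U)^{-3}\le C\varepsilon^{-3-4\alpha}$. Let $e_0$ be the bottom of the spectrum of
$$\mathcal H=H_m+d\Gamma(U)+\mu\varepsilon^2(\mathcal N-N)+2A\varepsilon^7(\mathcal N-N)^2.$$
It suffices to prove the bound of Proposition 5 for $e_0$. We may assume $e_0\le-A\varepsilon^{-3}+B\varepsilon^{-1}$.

For a small fixed $\eta_0>0$ and $0<\tau\le\varepsilon^2$, minimize over normalized vectors the functional
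$$\mathcal J_\tau(\Psi)=\langle\mathcal H+\tau\mathcal N\rangle-\langle\phi,\varpi\phi\rangle,\qquad \varpi(p)=\tau+\frac{\eta_0\,p^2}{(1+|p|)^{1/2}}\,1_{|p|>\varepsilon^{1-\alpha}}.$$
The terms containing $\tau$ add up to $\tau n_+$. A minimizer $\Psi$ exists, because Lemma 1 and the confining potential make minimizing sequences precompact, with $\phi$ precompact in $H^{3/4}$.

Define $\mathcal K=\mathcal H+\tau\mathcal N-\xi(\varpi\phi)-\text{const}$, with the constant chosen so that $\langle\mathcal K\rangle=0$. In any other state $\Psi'$,
$$\langle\mathcal K\rangle'=\mathcal J_\tau(\Psi')-\mathcal J_\tau(\Psi)+\langle\phi'-\phi,\varpi(\phi'-\phi)\rangle.$$
Therefore, for real $f$,
$$\mathcal K\ge0,\qquad \mathcal K\Psi=0,\qquad \mathcal K\ge\xi(f)-\langle f,\varpi^{-1}f\rangle.\tag{6.1}$$
Lemma 1 also gives, uniformly for small $\eta_0$,
$$\mathcal T+d\Gamma_b(p^2)+d\Gamma(U)+\varepsilon^7\mathcal N^2\le C(\mathcal K+\varepsilon^{-3}).\tag{6.2}$$
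In particular, $u$ is bounded in $H^1$.

Testing $\mathcal K\Psi=0$ with truncated powers of $\mathcal N$ shows inductively that every $\mathcal N^j\Psi$ lies in the form domain. This justifies the commutator calculations below.

Fix a smooth radial $0\le\theta\le1$ with $\theta=1$ for $|p|\le1$, $\theta=0$ for $|p|\ge2$, and $\sqrt{1-\theta}$ smooth. Put
$$b^\kappa=\theta(p/\kappa)b,\quad \rho_\kappa(x)=b_x^{\kappa*}b_x^\kappa,\quad \mathcal K_x=1+U(x)+\mathcal K,\quad \Theta=1+\mathsf d^2/\varepsilon.$$
Write $f\in\mathcal S_\kappa(x)$ if $f=\kappa^{3/2}F(\kappa(\cdot-x))$ with $\|\langle\cdot\rangle^4F\|_{H^1}\le C$.

**Lemma 6.** *For $\tau=\varepsilon^{11/4}$, the minimizer satisfies $\mathcal J_\tau(\Psi)\le e_0+o(\varepsilon^{-1})$ and*
$$\rho_\kappa(x)\le C\Theta^{1/2}(\kappa+\kappa^{13/4})\,\mathcal K_x\qquad(\kappa\ge\varepsilon^{1/5}),\tag{6.3}$$
$$n_+\le C\Theta^{1/2}\varepsilon^{-3-4\alpha},\qquad \int\langle b_x\Psi,\mathcal K_xb_x\Psi\rangle\,dx\le n_++C\varepsilon^{-3}.\tag{6.4}$$
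*If $\Theta$ and $U(x)$ are bounded, then*
$$\|\xi(f_1)\cdots\xi(f_j)\Psi\|\le C\qquad(j\le3,\ f_i\in\mathcal S_1(x)).\tag{6.5}$$

*Proof.* **A single-mode inequality.** Let $f\in\mathcal S_\kappa(x)$, with $\kappa\ge\varepsilon$, have only a $c$-component or only a $d$-component. Write $\xi=\xi(f)$. Conjugation by $e^{it\xi}$ shifts that component of the field, and $Q$ is affine in the shift. So the even part of $e^{-it\xi}\mathcal Ke^{it\xi}$ is
$$\mathcal K+t^2\mathcal C+2A\varepsilon^7\|f\|^4t^4,\qquad \mathcal C=-\tfrac12[\xi,[\xi,\mathcal K]].$$
In any state $\Psi'$, with $\varrho(y)=\|a_y\Psi'\|$,
$$\langle\mathcal C\rangle'\le C\Big(\|\nabla f\|^2+\int(1+U)|f|^2+\varepsilon^7\langle\mathcal N\rangle'+\varepsilon^2\|f\varrho\|_{6/5}^2+\varepsilon^4\|f\|_{6/5}^2\|\varrho\|_6^2\Big).\tag{6.6}$$
For the interaction we used the Hardy–Littlewood–Sobolev inequality. For its pairing terms we also used $\|a^*(F)\Psi'\|\le\|a(F)\Psi'\|+\|F\|$ and Hardy's inequality $\|v(y-\cdot)f\|_2\le2\|\nabla f\|_2$.

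Since $\|\varrho\|_6^2\le C\langle\mathcal T\rangle'$, (6.2) and (6.6) imply
$$\mathcal C\le C(\kappa^2+\varepsilon^{-1}\kappa^{-1})\,\mathcal K_x.\tag{6.7}$$

Suppose in general that $\mathcal C\le\Gamma\mathcal K_x$ with $\Gamma\ge1$, and that $\langle f,\varpi^{-1}f\rangle\le\chi$. By (6.1), $4\chi\mathcal K\ge2y\xi-y^2$ for every real $y$. Multiply on both sides by $G(\xi-y)$, where $G^2$ is the Gaussian density of variance $s^2$, and integrate over $y$. The right side becomes $\xi^2-s^2$. On the left, $\mathcal K$ becomes the average of $e^{-it\xi}\mathcal Ke^{it\xi}$ over a centered Gaussian $t$ of variance $1/(4s^2)$. Choosing $s^2=1+\sqrt{\chi\Gamma}$ gives
$$\xi^2\le4\chi\mathcal K+C(1+\sqrt{\chi\Gamma})\,\mathcal K_x.\tag{6.8}$$
We may take
$$\chi=C\big(\tau^{-1}\varepsilon^{3-3\alpha}\kappa^{-3}+\kappa^{-2}(1+\kappa)^{1/2}\big).$$

The operator $\rho_\kappa(x)$ is bounded by $C\kappa^3$ times a sum of four such squares $\xi^2$. Also, by (6.2), for $\kappa\le1$,
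$$n_+\le2\int_{U\le1}\langle\rho_\kappa\rangle+C\kappa^{-2}\varepsilon^{-3}.\tag{6.9}$$

**The energy bound.** First take $\tau=\varepsilon^{4+\alpha}$. The minimum is at most $e_0+C\tau N=e_0+o(\varepsilon^{-1})$. With $\kappa=\varepsilon^{1/3}$, (6.7)–(6.9) give $n_+\le C\varepsilon^{-11/3-6\alpha}$. Using this minimizer as a trial state for $\tau=\varepsilon^{11/4}$ costs $O(\varepsilon^{-11/12-6\alpha})=o(\varepsilon^{-1})$.

**Proof of (6.3).** From now on $\tau=\varepsilon^{11/4}$. Then $\chi\le C\kappa^{-2}(1+\kappa)^{1/2}$ for $\kappa\ge\varepsilon^{1/5}$. For $\kappa_1=\varepsilon^{-1/2}$, (6.7) and (6.8) give $\rho_{\kappa_1}(y)\le C\varepsilon^{-13/8}\mathcal K_y$. In the fourth term of (6.6), insert
$$\varrho(y)\le|\phi(y)|+\|b_y^{\kappa_1}\Psi'\|+\|(b-b^{\kappa_1})_y\Psi'\|.$$
The three contributions are bounded by $C(\kappa^{-2}+\kappa^{-1}\mathsf d^2/\varepsilon)$, $C\kappa^{-2}\langle\mathcal K_x\rangle'$ and $C\kappa\langle\mathcal K_x\rangle'$, respectively. Thus we may take $\Gamma=C\Theta(\kappa^2+\kappa^{-2})$. Now (6.8) gives (6.3), and (6.9) with $\kappa=1$ gives the first part of (6.4).

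**The sum rule.** Since $\mathcal K\Psi=0$,
$$\int\langle b_x\Psi,\mathcal Kb_x\Psi\rangle\,dx=\int\langle a_x^*[\mathcal K,a_x]\rangle\,dx=-\langle\mathcal T+d\Gamma(U)+2\mathcal W_m\rangle+O(\varepsilon^{-3}).$$
Lemma 1 and (6.2) give the second part of (6.4).

**Moments.** Under the hypotheses of (6.5), both $\xi^2$ and $\mathcal C$ are bounded above by $C(1+\mathcal K)$. The double commutator identities give
$$\langle\xi\mathcal K\xi\rangle=\langle\mathcal C\rangle,\qquad \langle\xi^2\mathcal K\xi^2\rangle=4\langle\xi\mathcal C\xi\rangle+O(\varepsilon^7).$$
Hence $\langle\xi^6\rangle\le C$. A general real field is a sum of two commuting fields of this type. Polarization and the commutation relations give (6.5). ∎

## 7. A priori estimates

Let $\Psi$ be the state of Lemma 6, and put $V=\sqrt{4\pi}\,\varepsilon\sigma\phi$. By (3.6), for a suitable $C_0\ge1$,
$$\|h^{-1/2}V1_{|p|\ge1}\|\le\Lambda_0:=C_0(1+\mathsf d/\varepsilon).$$
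For $\Lambda\ge8\Lambda_0$, write $\theta$ for $\theta(p/\Lambda)$ and define
$$\Upsilon=\sqrt{4\pi}\,\varepsilon\binom{h^{-1/2}Vh^{-1}(1-\theta)q}{h^{-1/2}\theta q},\qquad w=v(1-\theta^2)-2\Lambda_0^2v^2(1-\theta)^2.$$
Here $v$ and $w$ are Fourier multipliers. The function $\sqrt w$ is a smooth symbol of order $-1$, with uniform bounds, supported in $|p|\ge\Lambda$.

**Lemma 7.** $\langle{:}q\,w\,q{:}\rangle\ge-C\Lambda^{-1/7}\Theta^{1/2}(n_++\varepsilon^{-3})$.

*Proof.* A random finite family of real numbers $|t_i|\le1$ satisfies
$$\operatorname{Var}\sum t_i-\mathbb E\sum t_i^2\ge-2\,\mathbb E\sum_i|t_i|\min\Big(1,\sum_{j\ne i}|t_j|\Big)-4\min\Big(1,\mathbb E\sum|t_i|\Big)^2.\tag{7.1}$$
To see this, write the variance as $\mathbb E(y+\sum t_i)^2$. Where $\sum|t_i|>2$, drop the square. On the complementary event, expand it and minimize the expectation over $y$. That event has probability at least $1/2$ if $\mathbb E\sum|t_i|\le1$.

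A dyadic partition of unity writes the kernel of $w$ as
$$C\sum_{\lambda\in2^{\mathbb N}\Lambda}\lambda^4\int\psi_\lambda(\lambda(x-z))\,\psi_\lambda(\lambda(y-z))\,dz,$$
with real $|\psi_\lambda(x)|\le\langle x\rangle^{-12}$. In the Fock representation of $b$, apply (7.1) to $t_i=e_i\psi_\lambda(\lambda(x_i-z))$. After integration in $z$, the first error term is at most
$$C\lambda\int\langle b_x\Psi,\min(1,n_x)b_x\Psi\rangle\,dx,\qquad n_x=d\Gamma_b(\langle\lambda(\cdot-x)\rangle^{-6}).$$

Split $b=b^\kappa+(b-b^\kappa)$. Bound the minimum by $n_x$ on the first part and by one on the second. This gives
$$C\lambda\kappa^{-2}\varepsilon^{-3}+C\lambda\iint\langle\lambda(x-y)\rangle^{-6}\langle b_y\Psi,\rho_\kappa(x)b_y\Psi\rangle\,dx\,dy.$$
By (6.3) and (6.4), for $\kappa\ge1$ this is at most
$$C(\lambda\kappa^{-2}+\lambda^{-2}\kappa^{13/4})\,\Theta^{1/2}(n_++\varepsilon^{-3}).$$
The last term of (7.1) obeys the same bound. There we use the same splitting and the fact that $\min(1,t)^2\le tt_1+t_2$ whenever $t\le t_1+t_2$. Choose $\kappa=\lambda^{4/7}$ and sum over $\lambda$. ∎

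### The main inequality

We have $Q-\langle Q\rangle=\sigma\phi\cdot\xi+q$ and $\mathcal D^*\Upsilon=\sqrt{4\pi}\,\varepsilon Vh^{-1}q$. Therefore
$$\langle\mathcal W_m\rangle=\tfrac{\varepsilon^2}2\|v^{1/2}\langle Q\rangle\|^2+\big\langle\tfrac14{:}\xi K\xi{:}+\tfrac12\xi\cdot\mathcal D^*\Upsilon+\tfrac{\varepsilon^2}2{:}qvq{:}\big\rangle.$$
By the definitions of $w$ and $\Lambda_0$,
$$\tfrac{\varepsilon^2}2\langle{:}qvq{:}\rangle\ge\tfrac14\|\Upsilon\|_\Psi^2+\tfrac{\varepsilon^2}2\Big(\Lambda_0^2\|v(1-\theta)q\Psi\|^2+\langle{:}qwq{:}\rangle-n_+\int(v-w)\,\bar dp\Big).$$
Proposition 3 applies, because $[\xi,q]$ is linear in $b$ and $\langle b\rangle=0$.

Combine it with (3.2) and (2.1). Three small terms arise.

- The error in (3.2) is $O(\varepsilon^{-1+\alpha})$, by Hölder's inequality with weight $1+U$.
- For the number penalty, use $(\|\phi\|^2+n_+-N)^2\ge\frac12(\|\phi\|^2-N)^2-n_+^2$. Here $n_+=o(N)$ by (6.4).
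- The term containing $\eta_0$ is at most $2\eta_0\varepsilon^{-3}\mathsf d^2+o(1)$. Fix $\eta_0$ so small that (2.1) absorbs it.

Define
$$\Delta=\varepsilon^{-3}\mathsf d^2+\langle d\Gamma(U)\rangle+\varepsilon^2\|v^{1/2}\langle Q\rangle\|^2+\varepsilon^2\Lambda_0^2\|v(1-\theta)q\Psi\|^2.$$
We obtain
$$\begin{aligned}e_0+A\varepsilon^{-3}\ge{}&D(V)+\mathcal X+c\Delta+\varepsilon^2n_+\Big(\mu-\tfrac12\int v\theta^2\,\bar dp-C\Lambda_0^2/\Lambda-o(1)\Big)\\&-C\Lambda^{-1/7}\Theta^{1/2}(\varepsilon^2n_++\varepsilon^{-1})-o(\varepsilon^{-1}).\end{aligned}\tag{7.2}$$

**Lemma 8.** *After a translation and a phase rotation of each species,*
$$\|u-(\Phi,0)\|_{H^1}\le C\varepsilon,\qquad n_+\le C\varepsilon^{-3},\qquad \limsup_{\varepsilon\to0}\,\varepsilon^3\int_{|\varepsilon x|>R}\|b_x\Psi\|^2\le C/R.$$

*Proof.* **A first bound.** Take $\Lambda=8\Lambda_0$ in (7.2). Since $D\ge0$,
$$\varepsilon(\mathcal X+\Delta)\le C\Lambda_0(1+\varepsilon^3n_+),\qquad \Lambda_0^2\le C(1+\varepsilon\Delta).\tag{7.3}$$
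Also $\Theta^{1/2}\le1+\varepsilon^{1/2}\Lambda_0$. With (6.4), these give $\Lambda_0\le C\varepsilon^{-4\alpha}$, $\Theta\le2$ and $\mathcal X+\Delta\le C\varepsilon^{-1-8\alpha}$.

Translate so that the minimizer nearest to $u$ is $z\Phi$. Testing $\langle Q\rangle$ against $\Phi(\varepsilon\cdot)$ gives
$$|\bar z\sigma z|\le C(\mathsf d+\varepsilon^5n_++\varepsilon^{7/2}\Delta^{1/2}).$$
The functional $\mathcal J_\tau$ is invariant under phase rotations of the two species. We can therefore arrange
$$\|u-(\Phi,0)\|_{H^1}^2\le C(\varepsilon^3\Delta+\varepsilon^2).\tag{7.4}$$
Since $\int U|\phi|^2\le\Delta$ and $\sqrt U$ is $m$-Lipschitz, $U\to0$ on every region $|\varepsilon x|\le R$.

**Decay of the excitations.** For dyadic $1\le R\le\varepsilon^{-2\alpha}$, choose a smooth $0\le\chi\le1$ equal to one on $\{R\le|\varepsilon x|\le2R,\ U\le1\}$. For the largest $R$, omit the condition $|\varepsilon x|\le2R$. We can arrange that $|\nabla\chi|\le C\varepsilon$, and that $\operatorname{supp}\chi$ lies in $\{|\varepsilon x|\ge R/2,\ U\le2\}$ and has volume at most $CR^3\varepsilon^{-3}$.

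Put $\kappa=R^{-4}$ and split $\|\chi b\Psi\|^2$ into three momentum ranges. The range $|p|>1/\kappa$ contributes at most $C\kappa^2\varepsilon^{-3}$, by (6.2). The range $|p|<\kappa$ contributes at most $C\kappa R^3\varepsilon^{-3}+C\varepsilon^2\kappa^{-2}n_+$. This follows from (6.3) and $\|[\chi,\theta(p/\kappa)]\|\le C\varepsilon/\kappa$.

Let $I$ project onto the middle range. For a unit vector $e$ with $\mathsf Je=e$, put $S=(h^{-1/2}\chi Ie,\,0)$. Then $\xi(\mathcal D^*S\,\cdot)$ is $\sqrt2$ times a component of $I\chi b$. By (3.6), $\|S\|\le CR/\kappa$. Moreover,
$$LS-Sh=\big(h^{-1/2}[h,\chi]Ie,\ h^{-1/2}V^Te\,\chi I\big).$$
Applying $P_-$ gives $|L|P_-S+P_-Sh=-P_-(LS-Sh)$. Left and right multiplication commute on Hilbert–Schmidt operators, so
$$\||L|^{1/2}P_-S\|_2^2\le\|(LS-Sh)h^{-1/2}\|_2^2\le C\kappa^{-1}(\|\nabla\chi\|_2^2+\|V\chi\|_2^2).$$
The last inequality follows by integrating the kernels in momentum space.

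Since $\|\Upsilon S\|_\Psi^2\le C\|S\|^2\Delta$, (3.5) bounds the middle range by
$$CR^{10}\varepsilon^{-1-8\alpha}+CR^4\varepsilon^{-3}(R^3\varepsilon^2+e^{-cR}+\varepsilon^{2-8\alpha}).$$
Altogether $\|\chi b\Psi\|^2\le C\varepsilon^{-3}/R$.

The region $U>1$ contributes at most $\Delta$ to $n_+$. The region $|\varepsilon x|\le1$ contributes $O(\varepsilon^{-3})$, by (6.2) and (6.3). Summing over $R$ proves the last two claims. Then (7.3) and (7.4) prove the first. ∎

Now $\Lambda_0\le C$. Fix a large $\Lambda$, independent of $N$. By (7.2) and Proposition 4,
$$\mathcal X+\Delta\le C_\Lambda\varepsilon^{-1},\qquad \varepsilon D(V)\to\mathcal G.\tag{7.5}$$

## 8. Proof of Proposition 5

### Local fields

In this section a *symbol* is a function $f(X,p)\in C_c^\infty(\mathbb R^3\times(\mathbb R^3\setminus0))$. Put
$$f_x(y)=\int f(\varepsilon x,p)e^{ip(y-x)}\,\bar dp,\qquad S_f\psi=\int\psi(x)f_x\,dx.$$
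The operators $S_f$ are uniformly bounded, by Schur's test. Lemma 8 gives
$$\|V-V_0e_3\|_6+\|\nabla(V-V_0e_3)\|_2=O(\varepsilon^{1/2}).$$
Bernstein's inequality and $\nabla V_0=O(\varepsilon)$ therefore give $h^{1/2}(VS_f-S_{We_3f})\to0$ in norm.

The same holds with $h^{-1/2}$. Indeed, small output momenta involve only the part of $V$ with frequencies above a fixed positive constant. That part tends to zero in $L^3$, so (3.6) applies.

Thus $LS_F-S_{L^0F}\to0$ for vector symbols $F$, where $L^0$ is the symbol of $L$ at $m=0$, $V=We_3$. The resolvent identity and the Helffer–Sjöstrand formula extend this to $C_c^\infty$ functions of $L$.

The positive eigenvalues of $L^0$ are $h$ and $\Omega$, with unit eigenvectors
$$\mathsf n_c=2^{-1/2}(1,i,0,0,0),\qquad \mathsf n_d=2^{-1/2}(0,0,h/\Omega,i,W/\Omega).$$
Consequently, for $F=f\mathsf n_c$ or $F=f\mathsf n_d$,
$$\|(1+|L|)(1-P_+)S_F\|\to0.\tag{8.1}$$
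The same proof gives this with $F_x$ in place of $S_F$, uniformly in $x$.

Define operator families indexed by $x$:
$$c_f=c(f_x),\qquad q_f=q(f_x),\qquad \beta_f=\tfrac12\xi_3\big((\sqrt{\Omega/h}\,f)_x\big)+\tfrac i2\xi_4\big((\sqrt{h/\Omega}\,f)_x\big).$$
For such families, write $\langle O\rangle_{\rm av}=\varepsilon^3\int\langle O\rangle\,dx$ and $\|O\|_{\rm av}^2=\langle O^*O\rangle_{\rm av}$. Also put
$$\Xi_f^d=\Xi\big((f\mathsf n_d/\sqrt{2\Omega})_x\big),\qquad \Xi_f^c=\Xi\big((f\mathsf n_c/\sqrt{2h})_x\big),$$
$$\Xi_f^0=\Xi\big(-h^{-1/2}V\tilde f_x,\ h^{1/2}\tilde f_x\big),\qquad \tilde f=f\sqrt h/\Omega.$$
The last test vector lies exactly in $\ker L$. Its limiting symbol is $f$ times a unit vector.

By (7.5), $\|v(1-\theta)q\Psi\|^2\le C\varepsilon^{-3}$ and $\|\Xi_f^0\|_{\rm av}\le C\varepsilon$. The first bound controls $q_{(1-\theta)f}$, and the two together control $q_{\theta f}$. Hence $\|q_f\|_{\rm av}\le C$. Substituting the definitions now gives
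$$\Xi_f^d=\beta_f'+\varepsilon q_{fg/\Omega}+o(\varepsilon),\qquad \Xi_f^c=c_f'+o(\varepsilon),\qquad \Xi_f^0=2\varepsilon q_{fg^0}+o(\varepsilon),\tag{8.2}$$
with errors in $\|\cdot\|_{\rm av}$. The primed operators are linear in $\xi$, and their test functions differ from the unprimed ones by $o(1)$ in $\mathcal S_1(x)$. The symbol $g^0$ is given by
$$g^0=\sqrt\pi\,\frac{h^2\theta-W^2(1-\theta)}{\Omega h^{3/2}},\qquad (g^0)^2+\frac{g^2}\Omega=\frac{\pi\theta^2}h+\frac{\pi W^2(1-\theta)^2}{h^3}\ge\tfrac12v_0\theta^2.\tag{8.3}$$

### Local limits

By (3.5), (8.1) and (8.2), both $\|\beta_f\|_{\rm av}$ and $\|c_f\|_{\rm av}$ tend to zero. Normal ordering and (6.5) show that averaged expectations of products of at most four of these fields and their adjoints converge to their vacuum values. This also holds for fields centered at $x$ and $x+y$, with $y$ fixed.

In these variables $d=\sqrt{1+s^2}\,\beta-s\beta^*$. Lemma 8 controls the contribution to $n_+$ from large $|X|$. The bounds (6.2) and (6.3) control large and small momenta. Therefore
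$$\varepsilon^3n_+\to\iint s_p^2\,dX\,\bar dp=n_*.\tag{8.4}$$

Let $\eta(X,k,p)=\sum f_1(X,k)f_2(X,p)f_3(X,-k-p)$ be a finite sum of products of real symbols. Below, $\int$ means $\int dX\,\bar dk\,\bar dp$. Since $[c(f),q(f')]=d(ff')$,
$$\beta_{f_2}c_{f_3}q_{f_1}=q_{f_1}\beta_{f_2}c_{f_3}+[\beta_{f_2},q_{f_1}]c_{f_3}+\beta_{f_2}\,d(f_{3,x}f_{1,x}).$$
The averaged expectations of the first two terms tend to zero, by Cauchy–Schwarz. In the last term only the commutator survives. Hence
$$\sum\langle\beta_{f_2}c_{f_3}q_{f_1}\rangle_{\rm av}\to-\int\eta\,s_p.\tag{8.5}$$

### The lower bound on $\mathcal X$

Consider finitely many symbols $F$ as in (8.1). Pair each with a product $O$ of two of the primed fields. We claim that
$$\varepsilon^{-1}\Big|\sum\langle O\,\Xi(F_x)\rangle_{\rm av}\Big|\le(2\varepsilon\mathcal X_+)^{1/2}\,\varepsilon^{3/2}\Big\|\sum\int\bar F_x\otimes O^*\Psi\,dx\Big\|+o(1).\tag{8.6}$$

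For $P_+F_x$ this is Cauchy–Schwarz. For $P_0F_x$, (7.5) and (8.1) give $\|\Xi(P_0F_x)\|_{\rm av}=o(\varepsilon)$. Similarly $\|\Xi(P_-F_x)^*\|_{\rm av}=o(\varepsilon)$. So only $\langle[O,\Xi(P_-F_x)]\rangle_{\rm av}$ remains.

The commutator of $O$ with $\xi$ is linear and has expectation zero. The other part is $\varepsilon[O,q(\varphi_x)]$, where $\|\varphi_x\|_6\to0$ uniformly, by (8.1) and Sobolev's inequality. It is a sum of products of two linear fields. In each product, one test function $\psi$ satisfies $\|\langle\cdot-x\rangle^2\psi\|_2=o(1)$. Now
$$\|\xi(\psi)\Psi\|^2\le C\|\langle\cdot-x\rangle^2\psi\|_2^2\Big(1+\int\langle y-x\rangle^{-4}\|b_y\Psi\|^2dy\Big).$$
Since $n_+\le C\varepsilon^{-3}$, this part contributes $o(\varepsilon)$. This proves (8.6).

Apply (8.6) to
$$\sum\big\langle\beta_{f_2}'c_{f_3}'\,\Xi_{f_1}^d-\beta_{f_1}'\beta_{f_2}'\,\Xi_{f_3}^c\big\rangle_{\rm av}.$$
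The terms cubic in $\xi$ cancel exactly, since reordering them produces only linear terms. Evaluate the remaining term with (8.2) and (8.5). Evaluate the norm in (8.6) with Wick's rule, using the rapid decay of $\langle F_x,F'_{x+y}\rangle$ in $y$. With $\eta_s$ the symmetrization of $\eta$ in $k,p$, the result is
$$\Big|\int\frac{\eta\,g_ks_p}{\Omega_k}\Big|^2\le\liminf(\varepsilon\mathcal X_+)\int\Big(\frac{\eta^2}{\Omega_k}+\frac{2\eta_s^2}{h_{k+p}}\Big).$$

By approximation with symmetric cutoffs, we may take $\eta=g_ks_p-\Omega_k\zeta$. Then $2\eta_s=h_{k+p}\zeta$. By (2.2), both integrals equal $\int g_k^2s_p^2/\Omega_k-I_1$. Thus
$$\liminf\varepsilon\mathcal X_+\ge\int\frac{g_k^2s_p^2}{\Omega_k}-I_1.$$
Likewise, Cauchy–Schwarz applied to $\sum\langle\beta_{f_2}c_{f_3}\Xi_{f_1}^0\rangle_{\rm av}$ gives $\liminf\varepsilon\mathcal X_0\ge\int(g_k^0)^2s_p^2$. Adding the two bounds and using (8.3),
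$$\liminf\varepsilon\mathcal X\ge\tfrac12n_*\int v_0\theta^2\,\bar dp-I_1.$$

Insert this, (7.5) and (8.4) into (7.2). The integrals of $v\theta^2$ cancel, leaving
$$\liminf\varepsilon(e_0+A\varepsilon^{-3})\ge\mathcal G+\mu n_*-I_1-C\Lambda^{-1/7}.$$
Let $\Lambda\to\infty$ and use (2.3). This proves Proposition 5, and with it the lower bound in the Theorem. ∎

## 9. The upper bound

Take $m=\varepsilon^{20}$, so that $\mathcal W_0\le\mathcal W_m+\varepsilon^{22}\mathcal N^2$. Put $\phi=(\varepsilon^{-1}\Phi(\varepsilon\cdot),0)$. In this section $N$ may be any large real number.

### The quadratic part

We use the following case of [NNS, Theorems 1 and 2]. If $h\ge c>0$ and $K\ge0$ is real and Hilbert–Schmidt, then $d\Gamma_d(h)+\frac14{:}\xi_3K\xi_3{:}$ is diagonalized by a unitarily implementable Bogoliubov transformation.

For $K=V_0h^{-1}V_0$, the ground state energy is $\mathcal B(V_0)$. The lower bound is Proposition 3. For the upper bound, use the ground states of the approximants as trial states.

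Explicitly, put $Z=h^{1/2}V_0h^{-1/2}$ and $\hat\Omega=(h^2+ZZ^*)^{1/2}$. The Hamiltonian becomes $\mathcal B(V_0)+d\Gamma_\beta(\hat\Omega)$, where
$$d=\hat u\beta-\hat s\beta^*,\qquad \hat u,\hat s=\tfrac12\big(h^{-1/2}\hat\Omega^{1/2}\pm h^{1/2}\hat\Omega^{-1/2}\big).$$

We claim that
$$\limsup\varepsilon^3\|\hat s\|_2^2\le n_*,\qquad \|\hat s\|^2\le C\varepsilon^{-2}.\tag{9.1}$$
Indeed, $\hat s\hat s^*=\sinh^2(\frac12\log M)$ with $M=h^{-1/2}\hat\Omega h^{-1/2}\ge1$. The eigenvalues of $M$ are eigenvalues of $h^{-1}\hat\Omega$, whose singular values are those of $(1+T^2)^{1/2}$. Weyl's majorant theorem gives
$$\|\hat s\|_2^2\le\operatorname{Tr}\sinh^2\big(\tfrac14\log(1+T^2)\big),\qquad \|M\|\le1+\|T\|\le C\varepsilon^{-2}.$$
By the Birman–Schwinger principle, the number of eigenvalues of $T$ above $t$ is at most the number of negative eigenvalues of $p^2/2-V_0/t$. Weyl's law, dominated by the Cwikel–Lieb–Rozenblum bound $C\varepsilon^{-3}t^{-3/2}$, now proves (9.1).

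Translate the origin to a point $x$ with $\varepsilon x\to X$. By (3.6), $Z$ is uniformly bounded. Both $Z$ and $Z^*$ converge strongly to $W(X)$. Hence $\hat\Omega\psi\to\Omega\psi$ and $\hat\Omega^{1/2}\psi\to\Omega^{1/2}\psi$ for $\psi\in C_c^\infty$. It follows that the contractions $Z^*\hat\Omega^{-1}$ and $h^{1/2}\hat\Omega^{-1/2}$ converge strongly.

Put $\hat g=\sqrt\pi\,h^{-1/2}Z^*\hat\Omega^{-1/2}$. By Sobolev's inequality,
$$\hat s\psi\to s\psi,\qquad \hat g\psi\to g\psi\qquad\text{in }L^2_{\rm loc}.\tag{9.2}$$

### Three-particle correlations

Tile a region $|\varepsilon x|\le R$ by cubes $C_j$ of fixed side. In each cube, choose a real kernel $\eta_j(x,y,z)$ that is symmetric in $x,y$ and is a finite sum of products of functions in $C_c^\infty(C_j)$. Use only finitely many kernels up to translation, independently of $N$. Put
$$\psi_j=\tfrac12\int\eta_j(x,y,z)\,\beta_x^*\beta_y^*c_z^*|0\rangle,\qquad \Psi=\bigotimes_j\frac{|0\rangle+\varepsilon\psi_j}{(1+\varepsilon^2\|\psi_j\|^2)^{1/2}},$$
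with the vacuum in all other modes. In each cube, $2\mathcal N_c-\mathcal N_\beta$ annihilates $\Psi$. In particular $\langle b\rangle=0$.

This conservation law leaves only the exchange terms $c_x^*d_y^*d_xc_y$ in the quartic interaction, with $x,y$ in the same cube. For $x\in C_j$, the vector $c_x\Psi$ is $O(\varepsilon)$ times a state with $\beta$-density matrix at most $C(\varepsilon^2\Pi+\Pi_j)$. Here $\Pi_j$ projects onto the modes used in $C_j$, and $\Pi=\sum\Pi_j$. So the quartic energy is at most
$$\varepsilon^2\sum_j\iint_{C_j^2}v(x-y)\|d_yc_x\Psi\|^2\le C\varepsilon^4(\|\hat s\|_2^2+\operatorname{Tr}\Pi)=O(\varepsilon).$$

In the cubic interaction, only the terms $c\beta\beta$ and their adjoints within one cube survive. Together with the excitation energy $d\Gamma_\beta(\hat\Omega)+d\Gamma_c(h)$, they contribute
$$\varepsilon^2\sum_j\Big[\tfrac12\langle\eta_j,(\hat\Omega_1+\hat\Omega_2+h_3)\eta_j\rangle-2\int\big((\hat g\otimes\hat s\otimes1)\eta_j\big)(y,y,y)\,dy\Big]+O(\varepsilon).\tag{9.3}$$
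By (9.2), each bracket converges to its constant-coefficient value.

For a translation-invariant kernel $\eta(x-z,y-z)$, that value per unit volume is
$$\iint\Big(\tfrac12(\Omega_k+\Omega_p+h_{k+p})|\hat\eta|^2-2g_ks_p\hat\eta\Big)\bar dk\,\bar dp.$$
Its minimum is $-I_1\Phi(X)^2$, attained at $\hat\eta=\zeta$.

Given $\delta>0$, approximate this minimizer in $H^1$ by $C_c^\infty$ kernels that are piecewise constant and compactly supported in $X$. Cut them off smoothly to cubes of large fixed side, and approximate by finite sums of products. Then (9.3) is at most $(-I_1+\delta+o(1))\varepsilon^{-1}$. With (3.2) and Proposition 4,
$$\langle\mathcal T+\mathcal W_0\rangle\le-A\varepsilon^{-3}+(\mathcal G-I_1+\delta+o(1))\,\varepsilon^{-1}.\tag{9.4}$$

### Fixing the particle number

We have
$$\mathcal N=N+\|\hat s\|_2^2+\xi(\phi)+\mathcal N_c+d\Gamma_\beta(1+2\hat s^*\hat s)-(\beta^*\hat u^*\hat s\beta^*+\text{h.c.}).$$
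By (9.1), $\langle\mathcal N\rangle\le N'+o(N^{3/5})$, where $N'=N+n_*N^{3/5}$. The factors of $\Psi$ are independent, have centered fields, and contain at most three excitations each. Hence
$$\operatorname{Var}\mathcal N\le C\big(N+\varepsilon^{-3}+(1+\|\hat s\|^2)\|\hat s\|_2^2\big)\le CN.$$
Choose $N$ so that $N'$ is any prescribed large integer.

Adding a distant particle shows that $E(n)\le E(n-1)$. Tracing out one particle from an approximate ground state shows that $E(n-1)\le E(n)+Cn^{2/5}$. Consequently,
$$\varepsilon^{-4}\langle\mathcal T+\mathcal W_0\rangle\ge\langle E(\mathcal N)\rangle\ge E(N')-C\langle\mathcal N^{2/5}(\mathcal N-N')_+\rangle=E(N')-o(N).$$
Finally, $-AN^{7/5}=-AN'^{7/5}+\mu n_*N'+o(N')$. So (9.4) and (2.3) give
$$E(N')\le-AN'^{7/5}+(B+\delta+o(1))N'.$$
Since $\delta$ is arbitrary, the Theorem follows. ∎
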